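\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Four}{\on{Four}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\bF}{\mathbf F}
\newcommand{\Dt}{\widetilde D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fp}{\mathfrak p}

\title{A short construction of Hecke eigen-sheaves, and de Jong's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

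\maketitle

\section{Introduction}

\ssec{}
This note gives a shorter proof of the main theorem of Gaitsgory's paper \cite{GdJ},
which constructs Hecke eigen-sheaves for $GL_n$ with coefficients in a local field of
positive characteristic. That theorem was aimed at the following conjecture from \cite{DJ}.

\begin{conj}\label{dJ}
Let $X_0$ be a smooth projective geometrically connected curve over $\mathbb F_q$, and $\bF$
a local field of characteristic $l\nmid q$. If a continuous representation
$\rho:\pi_1(X_0)\to GL_n(\bF)$ is absolutely irreducible on the geometric fundamental
group, then the image of that subgroup is finite.
\end{conj}

Let $X$ be a smooth projective connected curve of genus $g$ over an algebraically closed
field $k$, and $l$ a prime invertible in $k$. The coefficient field $\bF$ will be a finite
extension of $\mathbb F_l((t))$, $\mathbb F_l$ or $\mathbb Q_l$. Let
$H:D(\Bun_n)\to D(\Bun_n\times X)$ be the Hecke functor of the standard representation.

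\begin{thm}\label{main}
Assume that $\on{char}(\bF)$ is zero or greater than $n$. Let $E$ be an absolutely
irreducible local system of rank $n$ on $X$. Then there is a cuspidal perverse sheaf
$\cS_E$ on $\Bun_n$, irreducible on each connected component, and an isomorphism
$H\cS_E\simeq E[1]\boxtimes\cS_E$ whose second iterate is $\Sigma_2$-equivariant.
\end{thm}

The main theorem of \cite{GdJ} is the case $\on{char}(\bF)>2n$. That paper also sketches an
extension to all $l\ne2$, with the Hecke property for all representations. We do not
recover this extension for sheaves. We do recover its arithmetic consequence: the Appendix
proves Conjecture \ref{dJ} for every $l$. I know of no earlier proof for $l=2$ and general $n$.

\ssec{}
The proof in \cite{GdJ} repeats the two papers \cite{FGV} and \cite{Ga} with the new
coefficients. One proves that the averaging functors $\Av^d_E$ vanish on $\Bun_{n'}$ for
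$n'<n$. One then takes Laumon's candidate for $\cS_E$ and shows in turn that it is clean,
that it descends to $\Bun_n$, that it has the Hecke property, and that it is cuspidal.

We drop the second half, and run the vanishing argument once more, for $n'=n$. That argument
either proves vanishing or produces an eigen-sheaf. Vanishing is excluded by an Euler
characteristic, so the eigen-sheaf exists. This is a geometric way of detecting $E$ by
the pole of a Rankin--Selberg $L$-function.

The vanishing argument is shortened too, and is given in full. A recursion on simple
perverse sheaves and one dimension count replace the Whittaker categories of \cite{Ga}.
The bar complex replaces the external exterior powers of \cite{GdJ}, and no Satake
equivalence over $X^{(d)}$ is needed.

\ssec{}
The plan of the vanishing argument is that of \cite{Ga}: pass to a quotient category on
which $H$ is exact, play the symmetric group against the irreducibility of $E$ (an idea
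credited there to Bernstein), and finish with Euler characteristics as in Braverman's
appendix. The chain of Fourier transforms is Laumon's \cite{La1}. The idea of reaching
$\Av^d_E$ from $\Av^1_E$ by a Koszul-type resolution comes from \cite{GdJ}. The lemmas of
Sect.~\ref{review} are known from \cite{La1,FGV,Ga,GdJ}, and we include their proofs.

Apart from general tools, one result is imported: the descent theorem of \cite{FGV} for
$\overline{\mathbb Q}_l$-sheaves, whose hypothesis we prove. For Theorem \ref{main} it
serves only to show that one integer, attached to the \emph{trivial} local system, is not
zero. The proof in \cite{GdJ} also takes its Euler characteristics from that source.

\ssec{}
In Sect.~\ref{review} we review the Hecke functors. In Sect.~\ref{quot} we state two
technical results and deduce the basic alternative. The vanishing theorem is proved in
Sect.~\ref{van} and Theorem \ref{main} in Sect.~\ref{glc}. The two technical results are
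proved in Sects.~\ref{deg} and \ref{sym}.

\section{Review of the Hecke functors}\label{review}

\ssec{}
For $n=1$, Theorem \ref{main} is geometric class field theory. So we assume $g\ge2$, as
otherwise there are no absolutely irreducible local systems of higher rank. The
hypothesis on $\on{char}(\bF)$ is in force until the Appendix.

We use the six operations and perverse sheaves on Artin stacks \cite{LO}, and ignore Tate
twists. Degrees are perverse degrees, and $h^i$ is perverse cohomology. Complexes are bounded
on each connected component unless we say otherwise. The \emph{constituents} of a complex
are the simple subquotients of its $h^i$. We write $\int$ for direct image with compact
supports, and $S$ for a scheme of parameters. If the fibers of $f$ have dimension $\le c$,
then $f^*$ and $f_!$ send $D^{\le0}$ to $D^{\le c}$; for $f_!$ and stacks, $c$ may be negative.

\ssec{}
Let $\Coh^d_0$ be the stack of torsion sheaves of length $d$. It is smooth of dimension $0$.
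Stratify $X^{(d)}$, and hence $\Coh_0^d$, by the multiplicities of the divisor. A stratum of
$X^{(d)}$ with $b$ distinct points has dimension $b$. Laumon's sheaf $\cL^d_E$ is the
intermediate extension of the local system with fiber $\bigotimes E_{x_i}$ on the open stratum.

Let $p$ and $q$ send an exact sequence of torsion sheaves to its middle term and to its two
ends. Put $P\star P'=p_!q^*(P\boxtimes P')$.

\begin{lem}\label{laumon}
\emph{(1)} A $\star$-product of Laumon sheaves, of total length $d$, is the intermediate
extension from the open stratum. Its restriction to a stratum with $b$ points lies in
$D^{\le b-d}$.

\emph{(2)} $\cL^d_{E\oplus E'}\simeq\bigoplus_{a+a'=d}\cL^a_E\star\cL^{a'}_{E'}$.

\emph{(3)} $q_!p^*\cL^{a+a'}_E\simeq\cL^a_E\boxtimes\cL^{a'}_E$.
\end{lem}

\begin{proof}
A product of constant sheaves is the direct image of the constant sheaf from a stack of
flags. By Springer's estimate, the flags in $J$ form a variety of dimension
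$\le\frac12(\dim\on{Aut}J-d)$. This gives the bound in (1), and by self-duality the rest of
(1), for such products. Hence, when $E$ is constant, $\cL^d_E$ is a sum of such products.
Since (1) is local on $X^{(d)}$, it follows in general, and (2) follows from it.

The isomorphism in (3) is clear on the open stratum. It remains to see that $q_!p^*$ takes
a product of constant sheaves to an intermediate extension. Stratify the pairs (flag in $J$,
subsheaf of $J$) by relative position. Each piece maps to the stack of induced flags on the
sub and on the quotient by an iterated vector bundle stack of rank $0$. So the result is a
successive extension of external products of sheaves as in (1).
\end{proof}

By this local description, $\cL^d_E$ also makes sense over the ring of integers of $\bF$ and
commutes with reduction.

\ssec{}
For $P\in D(\Coh^d_0)$ and $G\in D(\Bun_n\times S)$ put
$$H_PG(M,D)=\int_{M\subset M',\ \on{div}(M'/M)=D}P(M'/M)\otimes G(M')[nd].$$
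This is a complex on $\Bun_n\times X^{(d)}\times S$. Let $\Av_PG$ be its direct image along
$X^{(d)}$, so that $\Av_{P\star P'}=\Av_P\circ\Av_{P'}$. The functor $H$ is $H_P$ for $d=1$
and $P=\bF$. Put $\Av^d_E=\Av_{\cL^d_E}$.

Let $\Av^{-d}_E$ be the same integral with the roles of $M$ and $M'$ exchanged. It is
conjugate to $\Av^d_E$ under $M\mapsto M^*$, and it is left and right adjoint to
$\Av^d_{E^*}$. Verdier duality commutes with $H$ and exchanges $\Av^d_E$ and $\Av^d_{E^*}$.

We use the geometric Satake equivalence \cite{MV} (for modular \'etale sheaves see also
\cite{ALRR}) in the following form. Given $f:S\to X$, a representation $W$ of $GL_n$ acts
on $D(\Bun_n\times S)$ by a functor $W\cdot(-)$. Tensor products go to compositions and
exact sequences to triangles. A perverse sheaf on the stack of torsion sheaves of length
$a$ supported at $f(s)$ acts as a polynomial representation of degree $a$. For the standard
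representation $V$ and the graph $i$ of $f$,
\begin{equation}\label{graph}
V\cdot G=i^*HG[-1]=i^!HG[1],\qquad (\det\cdot\, G)(M,s)=G(M(f(s)),s).
\end{equation}
The iterate $H^{\boxtimes r}G$ is $\Sigma_r$-equivariant over $X^r$. Its restriction
$\Delta^![r-1]$ to the diagonal is $V^{\otimes r}\cdot G_X$, where
$G_X=G\boxtimes\bF_X[1]$ and $\Sigma_r$ permutes the tensor factors.

\ssec{}
The constant terms of $G$ are the integrals $\int G(M)$ over the stacks of extensions
$0\to M_1\to M\to M_2\to0$, with $M_1,M_2$ non-zero bundles. If they all vanish, $G$ is
\emph{cuspidal}. If the Harder--Narasimhan slopes of $M$ have a gap $>2g-2$, then $G(M)$ is a
constant term up to shift. So in each degree a cuspidal complex is extended by zero from a
quasi-compact open substack.

\begin{lem}\label{ct}
The constant term of $\Av^d_EG$ on $\Bun_{n_1}\times\Bun_{n_2}$ is a successive extension of
shifts of $\Av_E^{d_1}\boxtimes\Av_E^{d_2}$, $d_1+d_2=d$, applied to the constant term of $G$.
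The functor $H$ preserves cuspidality.
\end{lem}

\begin{proof}
Given $M_1\subset M\subset M'$, let $M_1'$ be the saturation of $M_1$ in $M'$, and put
$M_2'=M'/M_1'$ and $J_i=M_i'/M_i$. Stratify by the lengths $d_i$ of the $J_i$. Fix
$M_i\subset M_i'$ and the extension $M'$ of $M'_2$ by $M'_1$. The possible $M$ then form a
torsor under $\Hom(M_2,J_1)$. The map $M\mapsto M'/M$ makes this torsor an affine bundle,
with fiber $\Hom(M_2',J_1)$, over the stack of extensions of $J_2$ by $J_1$. By Lemma
\ref{laumon}(3), the integral over $M$ is a shift of
$\cL^{d_1}_E(J_1)\otimes\cL^{d_2}_E(J_2)$. For $H$, take $d=1$ and keep the point as a parameter.
\end{proof}

\begin{lem}\label{euler}
The Euler characteristics of the stalks of $\Av^{\pm d}_EG$ depend on $E$ only through its rank.
\end{lem}

\begin{proof}
A stalk is the cohomology of $\cL^d_E\otimes G$ on a projective variety. Choosing lattices
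and reducing does not change its Euler characteristic, so we may take $\bF$ finite. Then
the complexes for different $E$ are \'etale-locally isomorphic. By Deligne's theorem
\cite{Ill}, such complexes on a proper variety have the same Euler characteristic.
\end{proof}

\section{The quotient category}\label{quot}

The following will be proved in Sect.~\ref{deg}.

\begin{thm}\label{degen}
One can declare some simple perverse sheaves on each $\Bun_n\times S$ \emph{degenerate},
and call a complex degenerate if all its constituents are, so that the following hold.

\emph{(1)} Degeneracy is preserved by Verdier duality, by twisting $M$ by a fixed line
bundle, by tensoring with complexes on $S$, and by direct and inverse images along maps $S'\to S$.

\emph{(2)} $H$ preserves degeneracy, and $h^i(HG)$ is degenerate for $G$ perverse and $i\ne0$.

\emph{(3)} $\Hom(C,K)=0$ if $C$ is cuspidal and $K$ is degenerate.

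\emph{(4)} For $n\ge2$, the constant sheaf is degenerate.
\end{thm}

Let $\Dt(S)$ be the quotient of $D(\Bun_n\times S)$ by the degenerate complexes. It inherits
a t-structure, whose heart $\cA(S)$ is the Serre quotient of the category of perverse
sheaves. We omit $S$ if it is a point. By (2), $H$ is exact on these quotients. So is
$V\cdot(-)$, by \eqref{graph}, because $i^![1]$ is right exact and $i^*[-1]$ is left exact.
By (3), morphisms out of a cuspidal complex are the same in $D$ and in $\Dt$.

The second technical result will be proved in Sect.~\ref{sym}.

\begin{prop}\label{powers}
The functors $H_{\cL^d_E}$ and $\Av^d_E$ descend to $\Dt$.

\emph{(1)} For $G\in\cA$, the object $H_{\cL^d_E}G$ lies in $\cA(X^{(d)})$. On each non-open
stratum, its $*$-restriction lies in $\Dt^{<0}$ and its $!$-restriction in $\Dt^{>0}$.

\emph{(2)} If $h^1\circ\Av^1_E$ vanishes on $\cA$, then every $\Av^d_E$ is right exact on $\Dt$.
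\end{prop}

\ssec{}
Let $E$ be absolutely irreducible of rank $m\ge n$, and put
$$T=T_E=h^1\circ\Av^1_{E^*}.$$
This functor is right exact, and commutes with $H$ and with twists. Say that an object of
$\cA(X\times S)$ is \emph{of type $E$} if it has the form $E[1]\boxtimes K$. By absolute
irreducibility, $K\mapsto E[1]\boxtimes K$ is fully faithful and its image is closed under
subquotients.

By adjunction, the largest quotient of $HG$ of type $E$ is $E[1]\boxtimes TG$. Likewise, the
largest quotient of $H^{\boxtimes r}G$ of type $E$ in $i$ given variables is
$E^{\boxtimes i}[i]\boxtimes H^{\boxtimes(r-i)}T^iG$. In particular, $\Sigma_r$ acts on $T^rG$.

\begin{prop}\label{alt}
Let $G$ be a simple perverse sheaf on $\Bun_n$ with $TG\ne0$ in $\cA$. Then $m=n$, and
$HG\to E[1]\boxtimes TG$ is an isomorphism in $\cA(X)$. Moreover, $T^nG$ is the twist of $G$
by $\cO(x)$, for any $x\in X$, and $\Sigma_n$ acts on it trivially.
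\end{prop}

\begin{proof}
Let $a_r=\sum_{\sigma\in\Sigma_r}\on{sgn}(\sigma)\sigma$. On $V^{\otimes(n+1)}$ we have
$a_{n+1}=0$. On $V^{\otimes n}$ the idempotent $e=a_n/n!$ has image $\det$. The functor
$\Delta^![r-1]$ is right exact, so surjections between the objects above remain surjections
on the diagonal.

\smallskip\noindent\emph{Step 1: if $K\in\cA$ and $T^2K=0$, then $TK=0$.}
Let $Q_0,\dots,Q_n$ be the largest quotients of $H^{\boxtimes(n+1)}K$ of type $E$ in one of the
variables. Every quotient of $Q_i$ is of type $E$ in the $i$-th variable. For $j\ne i$, $Q_j$
has no such non-zero quotient, since $T^2K=0$. By Goursat's lemma, the map to
$\bigoplus Q_i$ is surjective. On the diagonal it gives an equivariant surjection
$$V^{\otimes(n+1)}\cdot K_X\twoheadrightarrow
\on{Ind}_{\Sigma_n}^{\Sigma_{n+1}}\bigl(E\otimes V^{\otimes n}\cdot(TK)_X\bigr).$$
Now $a_{n+1}$ kills the source, hence the target. So $a_n$ kills the inducing object, that is,
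$\det\cdot(TK)_X=0$. The fiber of this object at $x$ is a twist of $TK$, so $TK=0$.

\smallskip\noindent\emph{Step 2.}
By Step 1, $T^nG\ne0$. Apply $e$ to the surjection
\begin{equation}\label{surj}
V^{\otimes n}\cdot G_X\twoheadrightarrow E^{\otimes n}[1]\boxtimes T^nG .
\end{equation}
We obtain a surjection from $\det\cdot\,G_X$ onto $\bigoplus_{|\lambda|=n}S_\lambda(E)[1]\boxtimes N_\lambda$.
Here the $S_\lambda$ are the Schur functors and the $N_\lambda$ are the multiplicity objects
of the $\Sigma_n$-action on $T^nG$, with $N_{(1^n)}$ the invariants. The target is non-zero,
since $m\ge n$. The source is the image in $\cA(X)$ of a simple perverse sheaf. So this
surjection is an isomorphism.

Its fiber at $x$ identifies $\bigoplus S_\lambda(E_x)\otimes N_\lambda$ with the twist of $G$
by $\cO(x)$, which is simple. But $S_\lambda(E_x)$ is a line only if $m=n$ and
$\lambda=(1^n)$. This proves everything but the assertion on $HG$.

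\smallskip\noindent\emph{Step 3.}
Number the factors of $V^{\otimes(n+1)}\cdot G_X$ by $0,\dots,n$, and let $e$ act on the last
$n$. Let $K_i$ be the kernel of the map to the quotient of type $E$ in the $i$-th factor.
By Step 2, $e$ kills the kernel of \eqref{surj}. Since $V\cdot(-)$ is exact, $eK_i=0$ for
$i\ge1$. The relation $a_{n+1}=0$ reads
$$e=\sum_{i=1}^n e\circ(0\,i),$$
so $eK_0=0$ as well. Thus the $0$-th quotient map is injective on the image of $e$. On that
image it is the map $H(T^nG)\to E[1]\boxtimes T^{n+1}G$, tensored with $\det E$. Since $T^nG$
is a twist of $G$, we are done.
\end{proof}

\section{The vanishing result}\label{van}

\begin{thm}\label{vanish}
If $E$ is absolutely irreducible of rank $m>n$, then $\Av^d_E=0$ on $\Bun_n$ for $d>mn(2g-2)$.
\end{thm}

If $T_E\ne0$, then $T_EG\ne0$ for some simple $G$, because perverse sheaves have finite length
on quasi-compact open substacks. So Proposition \ref{alt} gives $T_E=T_{E^*}=0$ when $m>n$.
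The theorem therefore follows by induction from the next statement, which also allows $m=n$.

\begin{prop}\label{crit}
Let $E$ be absolutely irreducible of rank $m\ge\max(n,2)$, and let $d>mn(2g-2)$. Assume Theorem
\ref{vanish} in ranks $<n$. Then $\Av^{\pm d}_E$ takes cuspidal values. If moreover
$T_E=T_{E^*}=0$, then $\Av_E^{\pm d}=0$.
\end{prop}

We need a form of the Godement--Jacquet functional equation.

\begin{lem}\label{gj}
Let $B$ be a cuspidal complex on one component of $\Bun_n$, with $\int_{\Bun_n}B=0$. Then
$\Av^d_{\bF}B=0$ for $d>n(2g-2)$.
\end{lem}

\begin{proof}
Fix $M$. Let $I$ and $I'$ be the integrals of $B(M')$ over the pairs $(M',\phi)$, with
$\phi\in\Hom(M,M')$ and $\phi\in\Hom(M',M\otimes\Omega)$ respectively. Here
$\deg M'=\deg M+d$.

The locus $\phi=0$ contributes nothing, by hypothesis. Neither do the $\phi$ of rank strictly
between $0$ and $n$. Indeed, such a $\phi$ singles out a subbundle $N\subset M'$, its saturated
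image or its kernel, and is then a datum on $N$ or on $M'/N$ alone. After stratifying by the rank
and degree of $N$, we may integrate first over the extensions, and get a constant term.
So $I$ is the stalk of $\Av^d_\bF B$ at $M$, up to shift. Also $I'=0$, since the degrees allow no
injective $M'\to M\otimes\Omega$.

On a quasi-compact open substack carrying $B$, represent $R\Hom(M,M')$ by a map of vector bundles
$\delta:A\to A'$. Then $I$ and $I'$ are the integrals of $B$ over $\ker\delta$ and $\ker\delta^*$,
while its integrals over $A$ and $A'^*$ vanish. The stack
$\{(a,\xi)\in A\times A'^*:\langle\xi,\delta a\rangle=1\}$ is an affine bundle over both
$A-\ker\delta$ and $A'^*-\ker\delta^*$. Hence $I\simeq I'$ up to shift.
\end{proof}

\ssec{Proof of Proposition \ref{crit}}
Cuspidality follows from Lemma \ref{ct}, since $d_i>mn_i(2g-2)$ for one of $i=1,2$.

Assume $T_E=T_{E^*}=0$, and let $G$ be perverse on one component. By Proposition
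\ref{powers}(2), $\tau^{>0}\Av^d_EG$ is degenerate. By Theorem \ref{degen}(3) the map to it
from $\Av^d_EG$ is zero, so it vanishes. The same holds for $E^*$. By Verdier duality and
$M\mapsto M^*$, the functors $\Av^{\pm d}_E$ and $\Av^{\pm d}_{E^*}$ are therefore t-exact on
$D(\Bun_n)$ itself.

Put $B=\Av^{-d}_{E^*}G$, a cuspidal perverse sheaf. We claim that $\int B=0$. For $n\ge2$, this
is dual to Theorem \ref{degen}(3) applied to the constant sheaf. For $n=1$, the complex $\int B$
has $R\Gamma(X^{(d)},(E^*)^{(d)})$ as a tensor factor. This factor sits in a single degree,
by t-exactness applied to the constant sheaf. By Lemmas \ref{euler} and \ref{laumon}(2), its Euler
characteristic is the coefficient of $z^d$ in $(1-z)^{m(2g-2)}$. So it vanishes.

By Lemma \ref{laumon}, $\Av^d_{\bF^m}$ is a sum of compositions
$\Av_\bF^{d_1}\circ\dots\circ\Av_\bF^{d_m}$ of commuting functors. In each of them some $d_i$
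exceeds $n(2g-2)$, so $\Av^d_{\bF^m}B=0$ by Lemma \ref{gj}. By Lemma \ref{euler}, all stalks of
the perverse sheaf $\Av^d_EB$ have Euler characteristic zero. Hence $\Av^d_EB=0$, and
$$\Hom(B,B)=\Hom(G,\Av^d_EB)=0.$$
Thus $\Av^{-d}_{E^*}=0$. Its adjoint $\Av^d_E$ vanishes too, and so does the conjugate
$\Av^{-d}_E$. \qed

\section{Geometric Langlands conjecture}\label{glc}

\ssec{}
Let $n\ge2$. Suppose for the moment that $\on{char}(k)>0$, and let $\psi$ be an Artin--Schreier
sheaf. For a rank $n$ bundle $M$ and a non-zero $s:\Omega^{n-1}\to M$, put
\begin{equation}\label{whit}
\cS'_E(M,s)=\int_{M_0\subset M}\cL_E(M/M_0)\otimes\psi(e_1+\dots+e_{n-1}).
\end{equation}
Here $M_0$ has rank $n$ and carries a flag that begins with $s$, with successive quotients
identified with $\Omega^{n-1},\dots,\Omega,\cO$. The $e_i\in H^1(X,\Omega)$ are the classes of the
consecutive extensions. The following is the result that we import. Its vanishing hypothesis is
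Theorem \ref{vanish}.

\begin{thm}[{\cite[Sects.~3--6]{FGV}}]\label{fgv}
Let $E_0$ be an irreducible $\overline{\mathbb Q}_l$-local system of rank $n$, such that
$\Av^d_{E_0}=0$ on $\Bun_{n'}$ for $n'<n$ and $d>nn'(2g-2)$. Fix a line bundle $L^{est}$ of degree
$>(2n+2)(g-1)$. Over the bundles $M$ with $\Hom(M,L^{est})=0$, in each sufficiently large degree,
$\cS'_{E_0}$ is a shift of the pull-back of a non-zero perverse sheaf on $\Bun_n$. The bound on the
degree depends only on $g$, $n$ and $\deg L^{est}$.
\end{thm}

\begin{cor}\label{nonzero}
For any $k$, any local system $E$ of rank $n$ and all large $d$, the functor $\Av^{-d}_E$ on
$\Bun_n$ is non-zero.
\end{cor}

\begin{proof}
Let $\Psi$ be the $*$-extension of the constant sheaf from the open point of $\mathbb A^1/\Gm$.
Let $P$ be the $!$-direct image to $\Bun_n$ of $\bigotimes\Psi(e_i)$ from the stack of flagged
bundles $M_0$ as above, with the identifications forgotten. It is defined over $\mathbb Z_l$. By
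Lemma \ref{euler}, the Euler characteristics of the stalks of $\Av^{-d}_EP$ depend neither on $E$
nor on the coefficients. We show that one of them is non-zero. Taking $E$ trivial and spreading
out $X$, we may assume that $\on{char}(k)>0$.

Then $\Psi$ is a shift of the $!$-direct image of $\psi$ under $\mathbb A^1\to\mathbb A^1/\Gm$
\cite{La2}. So the stalk of $\Av^{-d}_{E_0}P$ at $M$ is a shift of the cohomology of $\cS'_{E_0}$ on
the projective space of sections $s$. An irreducible $E_0$ exists, since $\pi_1(X)$ has a free
pro-$l$ quotient of rank $2$. For it, Theorem \ref{fgv} shows that the Euler characteristic is
$\pm\dim\Hom(\Omega^{n-1},M)$ times that of the stalk of a non-zero perverse sheaf. This is
non-zero for some $M$.
\end{proof}

\ssec{Proof of Theorem \ref{main}}
By Proposition \ref{crit} and Corollary \ref{nonzero}, one of $T_E$ and $T_{E^*}$ is non-zero.
Verdier duality exchanges the theorems for $E$ and $E^*$, so we may assume that $T=T_E\ne0$.
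Choose a simple $G$ with $TG\ne0$.

\smallskip\noindent\emph{The eigen-object in $\cA$.}
Consider the objects $K\in\cA$ for which $HK$ is of type $E$. They include $G$, by Proposition
\ref{alt}. They are closed under subquotients, and under $T$ by the symmetry of $H^{\boxtimes2}$.
On them $T$ is exact. It also kills no non-zero object, because $\det$ is a summand of
$V^{\otimes n}$. So $T$ does not decrease length.

Since $T^nG$ is a twist of $G$, all the $G_j=T^jG$ are simple. Define $G_j$ for $j<0$ by twisting
back. We get one simple object on each component of $\Bun_n$, and isomorphisms
$HG_j\simeq E[1]\boxtimes G_{j+1}$. The group $\Sigma_2$ acts on the simple object $T^2G_j$ by a
sign. The sign is $+1$, since $\Sigma_n$ acts trivially on $T^nG_j$. So the second iterate is
equivariant.

\smallskip\noindent\emph{Lifting it to $\Bun_n$.}
Fix $d>n^2(2g-2)$. Over the open stratum of $X^{(d)}$, the eigen-property gives
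$$H_{\cL^d_{E^*}}G_{j-d}\simeq(E^*\otimes E)^{(d)}[d]\boxtimes G_j .$$
As $n$ is invertible in $\bF$, the right side has $\bF[d]\boxtimes G_j$ as a direct summand. By
Proposition \ref{powers}(1), the left side is the intermediate extension from the open stratum, and
so is $\bF_{X^{(d)}}[d]\boxtimes G_j$. Hence the splitting extends over $X^{(d)}$. Integrating over
$X^{(d)}$, we find that $G_j$ is a direct summand in $\Dt$ of
$$B=\Av^d_{E^*}G_{j-d}[-d].$$

By Proposition \ref{crit}, $B$ and its Verdier dual are cuspidal. So the idempotent of $B$ in $\Dt$
comes from an idempotent in $D(\Bun_n)$. It splits there, as idempotents do in any category with a
bounded t-structure. Let $\cS_j$ be the resulting summand.

Both $\cS_j$ and its dual are cuspidal, so there are no non-zero maps in either direction between
$\cS_j$ and a degenerate complex. Since $\cS_j\simeq G_j$ in $\Dt$, it follows that $\cS_j$ is
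perverse. It has just one non-degenerate constituent, and no degenerate sub or quotient, so it is
simple. Finally, $H\cS_j$, $H^{\boxtimes2}\cS_j$ and $E[1]\boxtimes\cS_{j+1}$ are cuspidal by Lemma
\ref{ct}. So the eigen-isomorphisms and their equivariance lift from $\Dt$ to $D$. Take
$\cS_E=\bigoplus_j\cS_j$. \qed

\section{Degenerate sheaves}\label{deg}

In this section we prove Theorem \ref{degen}.

\ssec{}
For a vector bundle of rank $r$, Laumon's homogeneous Fourier transform \cite{La2} is the functor
$\Four$ with kernel $\Psi(\langle\,,\rangle)[r-1]$ between the $\Gm$-quotients of the bundle and of
its dual. It is a t-exact equivalence and commutes with Verdier duality. The proofs do not depend on
the coefficients; see also \cite{Kh}.

Fix a line bundle $L$ and put $L_j=L\otimes\Omega^{j-n}$. Call a coherent sheaf $N$ \emph{good} if
$\Hom(N,L_{n+1})=0$. This is an open condition, inherited by quotients and by oversheaves of finite
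colength. Over the stack $C_j$ of good sheaves of generic rank $j\le n$, the spaces $\Hom(L_j,N)$ and
$\Ext^1(N,L_{j+1})$ form dual vector bundles. Let $\cV_j$ and $\cV_j^\vee$ be their quotients by $\Gm$.

Let $Y_j\subset\cV_j$ be the open locus of injective maps. For $j<n$, the stack $Y_{j+1}$ is also open
in $\cV_j^\vee$. Given a simple perverse sheaf $G$ on $Y_{j+1}\times S$, put
$$wG=\Four(G^{IC})|_{Y_j\times S},$$
where $G^{IC}$ is the intermediate extension to $\cV^\vee_j\times S$. This is simple or zero. Call $G$
\emph{generic} if $w^jG\ne0$. On $Y_1\times S$, every simple sheaf is generic.

Let now $G$ be simple on $\Bun_n\times S$. Restrict it to the good bundles, take the intermediate
extension $G^{IC}$ to $C_n\times S$, pull back to $Y_n\times S$, and shift. The result $G_L$ is a
simple perverse sheaf or zero. We call $G$ \emph{degenerate} if $G_L$ is generic for no $L$.

This notion is stable under duality and twisting. Part (4) of the theorem is clear, since the
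Fourier transform of the constant sheaf lives on the zero section.

\begin{lem}\label{transfer}
Let $\Phi:D(Z\times S)\to D^-(Z\times S')$ be triangulated functors, given for $Z=\cV_j^\vee$ and
$Z=Y_j$. Assume that they commute with restriction from $\cV_j^\vee$ to $Y_{j+1}$ and with
$\Four(-)|_{Y_j}$. If $G$ is simple on $Y_{j+1}\times S$ and $h^i(\Phi G)$ has a generic constituent,
then $G$ is generic and $h^i(\Phi w^jG)\ne0$.
\end{lem}

\begin{proof}
If $G'$ is that constituent, then $G'^{IC}$ is a constituent of $h^i(\Phi G^{IC})$. So $wG'$ is a
generic constituent of $h^i(\Phi wG)$. Now use induction on $j$.
\end{proof}

The lemma applies to tensor products with complexes on $S$, and to $f^*$ and $f_!$ for maps of
parameter schemes. Together with duality, this proves part (1).

\ssec{Proof of part (2)}
On the stacks $Y_j$ and $\cV_{j-1}^\vee$ of pairs $L_j\subset M$, define
$$RG(M,x)=\int_{M\subset M',\ M'/M\simeq k_x}G(M')[j-1].$$
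Here $M'$ is any coherent sheaf, and the isomorphism with $k_x$ is not part of the data. The functor
$R$ commutes with restriction, and with $\Four(-)|_{Y_j}$. Indeed, at $(N,L_j\to N)$ both composites
integrate the same complex over the pairs consisting of $N'\supset N$ and an extension of $N'$ by
$L_{j+1}$. The shifts agree because $\Ext^1(N',L_{j+1})$ has dimension one more than $\Ext^1(N,L_{j+1})$.

\smallskip
We claim that $R$ is right exact on $Y_1$. Put $J=M/L_1$ and $J'=M'/L_1$. Let $z$ be a uniformizer at
$x$, and write $J[z^i]$ for the kernel of $z^i$ on $J_x$. Stratify the correspondence by the least $i$
with $J'[z^i]\not\subset J$, and by
$$c=\dim J_x/(zJ_x+J[z^{i-1}]).$$
Given $M'$, there are finitely many choices of $x$, and $M$ is cut out by a linear form on
$J'_x/(zJ'_x+J'[z^{i-1}])$. This space has dimension $\le c+1$. So on our stratum the fibers over $M'$
have dimension $\le c$.

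Given $(M,x)$, the stack of all $M'$ has dimension $0$. On our stratum, the class of $J'$ in
$\Ext^1(k_x,J)=J_x/zJ_x$ lies in the image of $J[z^{i-1}]$, which has codimension $c$. Since
$\Ext^1(k_x,M)\to\Ext^1(k_x,J)$ is surjective, the fibers over $(M,x)$ have dimension $\le-c$. The two
bounds prove the claim.

\smallskip
Let $G$ be simple on $\Bun_n\times S$, and consider $RG_L$ over the locus where $M$ is a bundle. There
$M'$ is either a bundle or $M\oplus k_x$. The first case contributes the normalized pull-back of $HG$.
The second contributes that of
$$G^{IC}(M\oplus k_x)\otimes R\Gamma_c(B\Gm)[n].$$
Off the locus of bundles, $G^{IC}$ lies in degrees $\le-1$. The map $(M,x)\mapsto M\oplus k_x$ has fibers
of dimension $\le n+1$, and $R\Gamma_c(B\Gm)$ lies in degrees $\le-2$. So the second contribution lies in
degrees $\le-1+(n+1)-2-n=-2$.

Hence $h^i(RG_L)$ and the pull-back of $h^i(HG)$ agree over this locus for $i\ge0$. By Lemma
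\ref{transfer} and the claim, $h^i(HG)$ is degenerate for $i>0$, and also for $i=0$ if $G$ is degenerate.
Verdier duality gives the case $i<0$. \qed

\ssec{Proof of part (3)}
We may work in one degree. Then $C$ is extended by zero from a quasi-compact open substack, so we may
take for $K$ a simple degenerate sheaf $G$, and must show that $R\Hom(C,G)=0$. Choose $L$ so that all
bundles in this substack are good and receive a non-zero map from $L$. Let $C^{(n)}$ be the pull-back of
$C$, extended by zero to $Y_n\times S$. By the projective bundle formula, it suffices to show that
$R\Hom(C^{(n)},G_L)=0$.

Define $C^{(j)}$ by extending $C^{(j+1)}$ by zero to $\cV_j^\vee$, applying $\Four$, and restricting to
$Y_j$. We claim that the last step loses nothing, that is, the Fourier transform vanishes off $Y_j$.
Granting this, $R\Hom(C^{(n)},G_L)\simeq R\Hom(C^{(1)},w^{n-1}G_L)=0$.

Consider a point $s:L_j\to N$ off $Y_j$, so that $s$ lands in the torsion subsheaf $N_t$. The stalk there
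is an integral of $C(M)$ over the successive extensions $M$ of $N$ by $L_{j+1},\dots,L_n$, weighted by the
kernels $\Psi$. Goodness need not be imposed, since $C(M)=0$ unless $M$ is a good bundle. Let
$M_1\subset M$ be the preimage of $N_t$. The weights depend only on the filtered sheaf $M_1$ and on $s$.
So we may first fix these and integrate over the extensions of $N/N_t$ by $M_1$. If $M_1$ has torsion the
integrand is zero. Otherwise the integral is a constant term of $C$. \qed

\section{Symmetric powers}\label{sym}

In this section we prove Proposition \ref{powers}. Say that a functor has \emph{amplitude $\le c$} if it
descends to $\Dt$ and sends $\Dt^{\le0}$ to $\Dt^{\le c}$.

\begin{lem}\label{poly}
A polynomial representation $W$ of $GL_n$ of degree $a$ acts with amplitude $\le\max(a-2,0)$.
\end{lem}

\begin{proof}
Let $\Gamma^a$ be the $a$-th divided power of $V$. For $a\le n$, both $\Gamma^a$ and $\wedge^aV$ are
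summands of $V^{\otimes a}$, so they act exactly. For $a>n$ we have the Koszul resolution
$$0\to\Gamma^a\to\Gamma^{a-1}\otimes V\to\dots\to\Gamma^{a-n}\otimes\wedge^nV\to0 .$$
By induction $\Gamma^{a-i}$ has amplitude $\le a-i-1$ for $1\le i\le n$. So $\Gamma^a$ has amplitude
$\le(a-i-1)+(i-1)=a-2$. The bound for tensor products of divided powers follows. Every $W$ has a finite
left resolution by summands of sums of such products: they are projective generators for the Schur
algebra, which has finite global dimension \cite{AB}.
\end{proof}

In \cite[Sect.~4]{GdJ} every $W$ is asserted to act exactly. The argument in the arXiv version takes each
irreducible representation to be a quotient of a tensor product of exterior powers, which fails for
Frobenius twists. The weaker bound above avoids this point and is enough.

\begin{lem}\label{strata}
Let $P\in D^{\le c}$ be a complex on a stratum of $\Coh_0^d$ with $b$ points. Then $H_P$ has amplitude
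$\le c$ if $b=d$, and $\le c+d-b-1$ if $b<d$. The amplitude of $\Av_P$ is at most $b$ more.
\end{lem}

\begin{proof}
The assertion on $H_P$ can be checked after the finite \'etale cover of the stratum of $X^{(d)}$ that
numbers the points. Let $a_1,\dots,a_b$ be their multiplicities. We may assume that $P$ is a simple perverse
sheaf. Torsion sheaves at a point have finitely many isomorphism classes and connected automorphism groups.
So $P$ is the product of a perverse sheaf $\mathcal K$ on the cover with one $IC$-sheaf at each point. Hence
$H_PG=W_1\cdots W_b\cdot(G\boxtimes\mathcal K)$, where $W_i$ is polynomial of degree $a_i$ and acts at the
$i$-th point. Apply Lemma \ref{poly}, and note that $\sum\max(a_i-2,0)\le d-b-1$ when $b<d$. The assertion
on $\Av_P$ follows by integrating over the stratum.
\end{proof}

By Lemmas \ref{laumon}(1) and \ref{strata}, $H_{\cL^d_E}$ has amplitude $\le0$ over the open stratum and
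$\le-1$ over the others. Together with Verdier duality, this proves Proposition \ref{powers}(1).

\ssec{Proof of Proposition \ref{powers}(2)}
Write $\cL^a$ for $\cL^a_E$. The evident maps $\cL^a\star\cL^{a'}\to\cL^{a+a'}$ on the open stratum extend,
by Lemma \ref{laumon}(1), to an associative and commutative product. Let $\mathcal B_d$ be the part of
weight $d$ of the bar complex. Its term in degree $-r$ is the perverse sheaf
$$\bigoplus_{a_1+\dots+a_r=d,\ a_i>0}\cL^{a_1}\star\dots\star\cL^{a_r}.$$
We regard $\mathcal B_d$ as an object of $D(\Coh^d_0)$ by the realization functor \cite[3.1]{BBD}.

It suffices to show that $\Av_{\mathcal B_d}$ has amplitude $\le-1$. Indeed, by induction on $d$ the terms
with $r\ge2$ contribute amplitude $\le-2$. The remaining term $\cL^d[1]$ then has amplitude $\le-1$, as required.

Near a divisor $\sum_{i=1}^ba_ix_i$, the algebra $\bigoplus\cL^a$ is \'etale-locally the external product of
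$b$ copies of itself. By the Eilenberg--Zilber theorem, $\mathcal B_d$ is homotopy equivalent there to
$\mathcal B_{a_1}\boxtimes\dots\boxtimes\mathcal B_{a_b}$. The terms of this complex lie in degrees $\le-b$,
and each restricts to the stratum in degrees $\le b-d$. So the restriction of $\mathcal B_d$ lies in
$D^{\le-d}$. By Lemma \ref{strata}, a non-open stratum contributes amplitude $\le-d+(d-b-1)+b=-1$.

Let $\jmath$ be the embedding of the open stratum. There $\mathcal B_d\simeq\mathcal E[d]$, where $\mathcal E$
is a local system whose pull-back to the ordered configurations is $E^{\boxtimes d}$. We must show that
$h^d\circ\Av_{\jmath_!\mathcal E}$ vanishes on $\cA$. Now $\mathcal E$ is a quotient of $\jmath^*P$, where
$P=\cL^1\star\dots\star\cL^1$, and $d$ is the top degree. So we may replace $\mathcal E$ by $\jmath^*P$. The
non-open strata contribute to $\Av_P$ in degrees $\le b-1\le d-2$, so we may further replace
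$\jmath_!\jmath^*P$ by $P$. But $\Av_P=(\Av^1_E)^d$ is right exact by hypothesis. \qed

\section{Appendix: Proof of Conjecture \ref{dJ}}

Here $l$ is any prime not dividing $q$. We use Theorem \ref{fgv}, and Theorem \ref{vanish} with coefficients
of characteristic zero only. The Frobenius action on the deformation ring is the one studied in \cite{DJ}.
The new point is that $l$-torsion does not contribute to traces.

\ssec{}
The case $n=1$ is class field theory, so let $n\ge2$. Write $\bF=\mathbb F((t))$, enlarging $\mathbb F$ to
contain $\sqrt q$ and the values of $\psi$. We may assume that $\rho$ takes values in $GL_n(\mathbb F[[t]])$.
By \cite[Sect.~4]{DJ}, it suffices to find a non-zero cuspidal Hecke eigen-form with the eigenvalues given by
$\rho$.

Formula \eqref{whit} makes sense for a local system of free modules over a complete Noetherian local ring with
residue field $\mathbb F$. It commutes with change of ring and has perfect stalks. Let $f(M,s)$ be its trace
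function for $\rho$. By \cite{FGKV}, up to a factor depending on the degree, $f$ is the Whittaker series of
Piatetski-Shapiro and Shalika attached to the classes $\rho(\on{Fr}_x)$. That identity is checked place by place
for arbitrary Satake parameters, so it holds over $\bF$.

Thus $f$ is a non-zero cuspidal Hecke eigen-function of the pair $(M,s)$, and we must show that it does not
depend on $s$. Using the central character, we may twist $M$ so that it lies in the range of Theorem \ref{fgv}.

\ssec{}
Let $\pi$ be the geometric fundamental group and $\bar\rho$ the reduction of $\rho|_\pi$. Let $R^\square$ be the
framed deformation ring of $\bar\rho$ over the Witt vectors $W(\mathbb F)$. Put $R=R^\square[[u]]$, and let $\fp$
be the kernel of the surjection $R\to\mathbb F[[t]]$ given by $\rho$ and $u\mapsto t$.

Choose a Frobenius element $\Phi\in\pi_1(X_0)$ and lift $\rho(\Phi)$ to $\gamma\in GL_n(W(\mathbb F)[[u]])$.
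Conjugating the universal representation by $\Phi$ and by $\gamma^{-1}$ defines an automorphism $\varphi$ of $R$,
trivial modulo $\fp$. The universal local system $E_R$ acquires a $\varphi$-semilinear Frobenius structure that
lifts the one given by $\rho$.

\begin{lem}\label{reg}
The local rings $R_\fp$ and $R_\fp/l$ are regular, and $l\ne0$ in $R_\fp$.
\end{lem}

\begin{proof}
Put $N=n^2(2g-1)+1$. The ring $R^\square$ is a quotient of a power series ring in
$\dim Z^1(\pi,\on{ad}\bar\rho)$ variables. Characters of $\pi$ always lift, so obstructions lie in the kernel of
the trace $H^2(\pi,\on{ad}\bar\rho)\to H^2(\pi,\mathbb F)$. This map is onto, so there are at most
$\dim H^2(\pi,\on{ad}\bar\rho)-1$ relations. By the Euler characteristic formula on $X$, the variables outnumber
the relations by at least $N$. Hence $\dim R_\fp\ge N+1$.

The tangent space of $R_\fp/l$ is $Z^1(\pi,\on{ad}\rho)$, taken over $\bF$. It has dimension $N$, by absolute
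irreducibility. So $R_\fp$ is regular and $l$ is part of a regular system of parameters.
\end{proof}

\ssec{}
Proportional sections give isomorphic pairs $(M,s)$. So let $s_1,s_2$ be independent, and let $\mathbb A^1$ be
the line through them. The complexes
$$K_i=\on{Cone}\bigl(R\Gamma(\mathbb A^1,\cS'_{E_R})\to\cS'_{E_R}(M,s_i)\bigr)$$
are perfect over $R$ and carry a $\varphi$-semilinear Frobenius. To prove $f(M,s_1)=f(M,s_2)$, it suffices to
show that its trace on $K_i\otimes^L_R\bF$ is zero.

By Theorem \ref{fgv}, $K_i$ vanishes at every closed point of $\on{Spec}R[1/l]$ where the representation is
absolutely irreducible. That scheme is Jacobson, and absolute irreducibility is an open condition which holds at
$\fp$. So the cohomology of $(K_i)_\fp$ is killed by a power of $l$.

Let $Q$ be a finitely generated $R_\fp$-module with a semilinear endomorphism. By Lemma \ref{reg}, the trace on
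$Q\otimes^L_{R_\fp}\bF$ is defined, and it is additive in $Q$. If $lQ=0$, then $Q\otimes^L_{R_\fp}R_\fp/l$ has two
cohomology modules, in adjacent degrees. Both are $Q$ with its given endomorphism, because $\varphi(l)=l$. As
$R_\fp/l$ is regular, their contributions to the trace are defined, and they cancel. Filtering the cohomology of
$(K_i)_\fp$ by powers of $l$ completes the proof. \qed

\begin{thebibliography}{FGKV}

\bibitem[AB]{AB} K.~Akin, D.~Buchsbaum, \emph{Characteristic-free representation theory of the general linear
group II}, Adv. Math. \textbf{72} (1988).

\bibitem[ALRR]{ALRR} P.~Achar, J.~Louren\c co, T.~Richarz, S.~Riche, \emph{A modular ramified geometric Satake
equivalence}, arXiv:2403.10651.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[dJ]{DJ} A.~J.~de Jong, \emph{A conjecture on arithmetic fundamental groups}, Israel J. Math.
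\textbf{121} (2001), 61--84.

\bibitem[FGKV]{FGKV} E.~Frenkel, D.~Gaitsgory, D.~Kazhdan, K.~Vilonen, \emph{Geometric realization of Whittaker
functions and the Langlands conjecture}, J. Amer. Math. Soc. \textbf{11} (1998), 451--484.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer.
Math. Soc. \textbf{15} (2002), 367--417.

\bibitem[G1]{Ga} D.~Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands
correspondence}, Ann. of Math. \textbf{160} (2004), 617--682.

\bibitem[G2]{GdJ} D.~Gaitsgory, \emph{On de Jong's conjecture}, Israel J. Math. \textbf{157} (2007), 155--191;
arXiv:math/0402184.

\bibitem[Il]{Ill} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es
P.~Deligne)}, Ast\'erisque \textbf{82--83} (1981), 161--172.

\bibitem[Kh]{Kh} A.~Khan, \emph{The derived homogeneous Fourier transform}, arXiv:2311.13270.

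\bibitem[La1]{La1} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke
Math. J. \textbf{54} (1987), 309--359; \emph{Faisceaux automorphes pour $GL_n$: la premi\`ere construction de
Drinfeld}, alg-geom/9511004.

\bibitem[La2]{La2} G.~Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France \textbf{131}
(2003), 527--551.

\bibitem[LO]{LO} Y.~Laszlo, M.~Olsson, \emph{The six operations for sheaves on Artin stacks I, II}, Publ. Math.
IH\'ES \textbf{107} (2008); \emph{Perverse t-structure on Artin stacks}, Math. Z. \textbf{261} (2009).

\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups
over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\end{thebibliography}

\end{document}
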